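\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\medskip\noindent{\sc Step #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

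\title{The Salem--Zygmund law for random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a Steinhaus or a squarefree Rademacher random multiplicative function, and let $\kappa$ be the density of its support. We prove that, almost surely,
\[
\max_{\theta\in\RR}\Big|\sum_{n\le x}f(n)e^{2\pi in\theta}\Big|\sim\sqrt{\kappa x\log x}.
\]
In the Steinhaus case this is the almost sure form of a conjecture of Benatar, Nishry and Rodgers. They made the same conjecture for completely multiplicative random signs, and we show that there it is false. We also maximize over all real polynomial phases of degree at most $d$. For $d\le3$ the maximum is almost surely asymptotic to $(\frac12d(d+1)\kappa x\log x)^{1/2}$. This Gaussian law breaks down in degree four: for every $d\ge4$ the maximum is almost surely $\sqrt x(\log x)^{d^2/(4d+8)+o(1)}$.
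\end{abstract}

\noindent\textit{Key words:} random multiplicative functions; Salem--Zygmund theorem; Weyl sums; predictable quadratic variation; random Euler products.

\smallskip
\noindent\textit{2020 Mathematics Subject Classification:} Primary: 11K65, 60F15; Secondary: 11L15, 11L40, 42A05, 60G42.

\section{Introduction and main results}

Attach independent random variables $f(p)$ to the primes. In the \emph{Rademacher model} (R) they are uniform on $\{-1,1\}$, and $f$ is the multiplicative function with these values that vanishes off the squarefree integers. In the \emph{Steinhaus model} (S) they are uniform on the unit circle, and $f$ is completely multiplicative. The support of $f$ has density
\[
\kappa=6/\pi^2\quad\text{in (R)},\qquad\kappa=1\quad\text{in (S)}.
\]
The letter $f$ always refers to one of these two models. Write $e(t)=e^{2\pi it}$ and $\TT=\RR/\ZZ$. For $d\ge1$ and $\alpha\in\TT^d$, put $\alpha(n)=\alpha_1n+\dots+\alpha_dn^d$ and
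\[
M(x,\alpha)=\sum_{n\le x}f(n)e(\alpha(n)),\qquad M_d^*(x)=\max_{\alpha\in\TT^d}|M(x,\alpha)|.
\]

Since Wintner \cite{Wintner} proposed (R) as a model for the M\"obius function, a basic question has been which almost sure laws for independent variables survive the multiplicative dependence. Buraczewski and Iksanov \cite{BI} study the law of the iterated logarithm from this point of view. They recover its classical constants for $M(x,0)$ after dividing by a random quadratic variation, and they show that this quadratic variation has no deterministic equivalent.

We consider the corresponding law for the maximum over all frequencies. For independent signs $\xi_n$, Salem and Zygmund \cite{SZ} found the order of this maximum, and Hal\'asz \cite{Halasz} proved that
\[
\max_\theta\Big|\sum_{n\le x}\xi_ne(n\theta)\Big|\sim\sqrt{x\log x}\qquad\text{almost surely}.
\]
Benatar, Nishry and Rodgers \cite[Section~1.4]{BNR} conjectured that the same asymptotic formula holds in probability for the Steinhaus model and for completely multiplicative random signs. They suggested that it might even hold almost surely. To our knowledge, the best upper bound so far has been theirs, namely $\sqrt x\exp(3\sqrt{\log x\log\log x})$. We settle the conjecture for both models, with opposite answers.

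\subsection{Main results}

\subsubsection{The Salem--Zygmund law}

\begin{theorem}\label{thm:linear}
In both (R) and (S), almost surely,
\[
\lim_{x\to\infty}\frac1{\sqrt{\kappa x\log x}}\max_{\theta\in\RR}\Big|\sum_{n\le x}f(n)e(n\theta)\Big|=1.
\]
\end{theorem}

In contrast with \cite{BI}, the normalization is deterministic. The reason is that the quadratic variation is sharply concentrated unless $\theta$ is very close to a rational with small denominator.

\subsubsection{Polynomial phases}

Theorem~\ref{thm:linear} is the case $d=1$ of the next result. Put $D=d(d+1)/2$. For independent signs, a union bound over about $x^D$ phases bounds the maximum by $O(\sqrt{x\log x})$ in every degree. For multiplicative coefficients this remains true only up to degree three.

\begin{theorem}[Transition in degree four]\label{thm:poly}
In both (R) and (S), almost surely as $x\to\infty$,
\begin{align}
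M_d^*(x)&\sim\sqrt{\kappa Dx\log x}&&\text{if }d\in\{1,2,3\},\label{eq:low}\\
M_d^*(x)&=\sqrt x\,(\log x)^{\frac{d^2}{4d+8}+o(1)}&&\text{if }d\ge4.\label{eq:high}
\end{align}
\end{theorem}

For $d=4$ the exponent is $2/3$. Here is an informal explanation. A Dirichlet character modulo $\ell^{d+1}$, with $\ell$ a large prime, is a polynomial phase of degree at most $d$ on each reduced class modulo $\ell$. Hence $M_d^*(x)\ge\ell^{-1}|\sum_{n\le x}f(n)\chi(n)|$. There are about $H^{d+2}$ such characters with $\ell\approx H$. The square of each twisted sum exceeds $x(\log x)^b$ with probability about $(\log x)^{-b-b^2/4}$. The best choice is $b=d$, and the resulting exponent exceeds $1/2$ exactly when $d\ge4$.

\subsubsection{Completely multiplicative signs}

In the \emph{extended Rademacher model} (E), $g$ is the completely multiplicative function whose values at the primes are independent and uniform on $\{-1,1\}$. This is the function called Rademacher in \cite{BNR}.

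\begin{theorem}\label{thm:extended}
There is an absolute constant $c>0$ such that, for every $\lambda\ge1$,
\[
\liminf_{x\to\infty}\PP\Big(\max_\theta\Big|\sum_{n\le x}g(n)e(n\theta)\Big|^2>\lambda x\log x\Big)\ge\frac c\lambda.
\]
In particular, the maximum divided by $\sqrt{x\log x}$ does not converge in probability to any constant. Almost surely, the maximum is $O(\sqrt x(\log x)^{3/2})$.
\end{theorem}

The large values occur at rationals with denominator $(\log x)^{2+o(1)}$, and they are caused by quadratic characters. We do not determine whether the normalized maximum in (E) is tight.

\subsection{Historical background}

\subsubsection{Exponential sums}

Table~\ref{tab:history} lists the earlier bounds for linear phases. The proofs in \cite{BNR} use moments over the circle. The same paper shows that the expected moments cease to be Gaussian near the order $\sqrt{\log x}$, whereas moments of order $\log x$ are needed to locate the maximum. Hardy \cite{Hardy} conditioned on the small primes. He obtained a lower bound of the right order, and a polylogarithmic upper bound for the part of the sum with a very large prime factor. Soundararajan and Xu \cite{SX} proved a central limit theorem at a fixed $\theta$ satisfying a Diophantine condition. For deterministic multiplicative coefficients we refer to Montgomery and Vaughan \cite{MVexp} and, in higher degree, to Bordignon, Bortolotto and Kerr \cite{BBK}.

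\begin{table}[ht]
\centering\small
\caption{Earlier bounds for the maximum $m(x)$ over $\theta$, divided by $\sqrt x$. The label I means independent signs. The last three rows hold with probability $1-o(1)$.}\label{tab:history}
\smallskip
\begin{tabular}{@{}ll>{\raggedright\arraybackslash}p{80mm}@{}}
\toprule
Work&Model&Result\\
\midrule
Salem--Zygmund \cite{SZ}&I&$m(x)\asymp\sqrt{\log x}$ almost surely.\\
Hal\'asz \cite{Halasz}&I&$m(x)\sim\sqrt{\log x}$ almost surely.\\
Benatar--Nishry--Rodgers \cite{BNR}&S, E&$(\log x)^{1/6-\varepsilon}\le m(x)\le\exp(3\sqrt{\log x\log\log x})$.\\
Hardy \cite{Hardy}&R, S&$m(x)\ge\frac4{29}\sqrt{\kappa\log x}$.\\
Hardy \cite{Hardy}&S&Upper bound $(\log x)^{7/4+\varepsilon}$ for the sum over integers with a prime factor at least $x^{0.8}$.\\
\bottomrule
\end{tabular}
\end{table}

\subsubsection{Untwisted sums and their moments}

The almost sure fluctuations of $M(x,0)$ have size $\sqrt x(\log\log x)^{1/4+o(1)}$. The lower bound is due to Harper \cite{HarperLarge}. The upper bound is due to Durkan and Pearce-Crump \cite{DPC} and was refined by Verreault \cite{Verreault}. Harper \cite{HarperHigh} also showed that in (S) the $2\rho$th moment is $x^\rho(\log x)^{(\rho-1)^2+o(1)}$ for fixed $\rho\ge1$. This exponent is the source of \eqref{eq:high}. Sums in (E) have heavier tails, as shown by Atherfold, Gerspach and Hamdan \cite{AGH}. Theorem~\ref{thm:extended} reflects that difference.

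\subsubsection{Methods taken from earlier work}

The martingale indexed by the largest prime factor goes back to Harper \cite{HarperCLT}. Smoothing over the prime and interpolating between test points are devices of Lau, Tenenbaum and Wu \cite{LTW}. We use them, together with the exponential martingale inequality, in much the same way as \cite{BI}. Hardy \cite{Hardy} applied the Brun--Titchmarsh inequality to remove the numerator of a rational frequency from a conditional variance, and we do so too. The passage from Euler products to conditional variances follows Harper \cite{HarperHigh,HarperLarge}.

\subsection{Notation and organization of the proof}

We write $P(n)$ and $P^-(n)$ for the largest and the smallest prime factor of $n$, with $P(1)=1$ and $P^-(1)=\infty$, and $\omega(n)$ for the number of distinct prime factors. Put $\iota(n)=|f(n)|^2$. This is a deterministic function, and $\E f(m)\overline{f(n)}=\iota(n)\1_{m=n}$. The symbol $\1_{\rm R}$ equals $1$ in (R) and $0$ in (S). The sigma-fields $\FF_z$ and $\FF_{z-}$ are generated by the values at primes $p\le z$ and $p<z$. We write $\|\cdot\|_k$ for the $k$th moment norm, $\|\cdot\|_\TT$ for the distance to $\ZZ$, and $\mathsf L(s,\chi)$ for a Dirichlet $L$-function.

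The degree $d$ is fixed. The constants $c,C>0$ depend only on $d$ unless stated otherwise, and they may change from line to line. Implied constants may also depend on parameters that have been declared fixed. We put
\[
\rho=\max\{2,1+d/2\},\qquad\beta=(\rho-1)^2/\rho.
\]
Thus $\beta=\frac12,\frac12,\frac9{10}$ for $d=1,2,3$, and $\beta=d^2/(2d+4)>1$ for $d\ge4$.

Section~\ref{sec:nt} contains the deterministic estimates and defines the height of a phase. Section~\ref{sec:upper} proves the upper bounds. For phases of large height, the main difficulty comes from smooth integers, since their martingale has too few steps for its quadratic variation to concentrate strongly enough. We remove the largest prime factors one at a time until their product is large. Each removal costs a power of $\log x$, and the scarcity of the integers that require it pays for this cost. The resulting iterated quadratic variation is concentrated, as we show in Appendix~\ref{app:conc}. Phases of small height contribute at most $\sqrt x(\log x)^{\beta/2+o(1)}$, which is proved in Appendix~\ref{app:major}. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:extended} proves Theorem~\ref{thm:extended}.

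\section{Number-theoretic estimates}\label{sec:nt}

Classical facts about primes and characters are taken from \cite{MV}. Define the \emph{height} of $\alpha\in\TT^d$ at scale $N\ge1$ by
\[
h_N(\alpha)=\min_{q\ge1}\max\{q,\,N\|q\alpha_1\|_\TT,\dots,N^d\|q\alpha_d\|_\TT\},
\]
where $q$ runs over the integers. For an integer $r\ge1$ put $r*\alpha=(r^i\alpha_i)_{i\le d}$, so that $(r*\alpha)(n)=\alpha(rn)$.

\begin{lemma}\label{lem:height}
\textup{(a)} If $1\le N'\le N$, then $h_{N'}(\alpha)\le h_N(\alpha)\le(N/N')^dh_{N'}(\alpha)$.

\textup{(b)} If $m_i$ are integers with $1\le|m_i|\le m$, then $h_N(\alpha)\le m^dh_N(m_1\alpha_1,\dots,m_d\alpha_d)$.

\textup{(c)} The set $\{h_N\le H\}$ has Haar measure at most $2^dH^{d+1}N^{-D}$. For positive integers $K,N$, it contains at most $(3K)^dH^{d+1}$ points with $KN^i\alpha_i\in\ZZ$ for all $i$.
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), multiply the minimizing $q$ on the right by $|m_1\cdots m_d|$. For (c), fix $q\le H$. Then $\alpha_i$ lies in a union of $q$ arcs of length $2H/(qN^i)$.
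\end{proof}

\begin{lemma}\label{lem:weyl}
\textup{(a)} For every interval $I\subset(0,N]$, we have $\sum_{n\in I}e(\alpha(n))\ll Nh_N(\alpha)^{-c}$.

\textup{(b)} If $U,V\ge1$ and $|\xi_u|,|\zeta_v|\le1$, then
\[
\sum_{u\le U,\,v\le V}\xi_u\zeta_ve(\alpha(uv))\ll UV\min\{U,V,h_{UV}(\alpha)\}^{-c}\log^3(2UV).
\]
The sum may be restricted by $(u,v)=1$, and by up to three conditions of the form $\phi(u)<\psi(v)$ or $\phi(u)\le\psi(v)$ with arbitrary real functions $\phi,\psi$.
\end{lemma}

\begin{proof}
For $I=(0,N]$, part (a) is Weyl's inequality in the form of \cite[Proposition~4.3]{GT}. A general interval is a difference of two initial ones, and Lemma~\ref{lem:height}(a) applies once $c\le1/d$.

Part (b) is a standard consequence, and we include the deduction. Suppose that the unrestricted sum has modulus $\eta UV>0$, and let $K$ denote various quantities of size $O(\eta^{-C})$. We show that $\min\{U,V,h_{UV}(\alpha)\}\le K$. We may assume that $U$ and $V$ exceed a large fixed power of $2/\eta$. By Cauchy--Schwarz in $v$, there is $u'$ such that
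\[
\Big|\sum_{v\le V}e(\alpha(uv)-\alpha(u'v))\Big|\ge\eta^2V/2
\]
for at least $\eta^2U/2$ values of $u$. By (a) and the pigeonhole principle, there are $q\le K$ and a set $\mathcal S$ of at least $U/K$ values of $u$ such that $\|q\alpha_i(u^i-u'^i)\|_\TT\le KV^{-i}$ for all $i$.

Fix $i$. The points $q\alpha_iu^i$, $u\le U$, have discrepancy at least $1/K$. The Erd\H os--Tur\'an inequality and (a) give a multiple $q_i\le K$ of $q$ with $q_i\alpha_i\equiv\theta\pmod1$ and $|\theta|\le KU^{-i}$. For $u\in\mathcal S$, the number $\theta(u^i-u'^i)$ has modulus at most $K$ and lies within $KV^{-i}$ of an integer. At least $U/K$ values of $u$ give the same integer. The $i$th powers of the largest and the smallest of them differ by at least $U^i/K$. Hence $|\theta|\le K(UV)^{-i}$. The denominator $q_1\cdots q_d$ now shows that $h_{UV}(\alpha)\le K$.

In an order condition, replace $\phi,\psi$ by their ranks among all values of the two functions. The condition then says that $\psi(v)-\phi(u)$ lies in an interval of $O(U+V)$ integers. Fourier inversion separates $u$ from $v$ at the cost of the $L^1$ norm of a Dirichlet kernel, which is $O(\log(2UV))$. Finally, write $\1_{(u,v)=1}=\sum_{m\mid(u,v)}\mu(m)$. Each term with $m\le E$ has the form already treated, and the other terms contribute $O(UV/E)$. Take $E$ to be a small power of the minimum.
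\end{proof}

We next classify the integers up to a large $N$. Put
\begin{equation}\label{eq:param}
L=\log N,\qquad y=\exp(L/\log^2L),\qquad\Delta=\exp(-\tfrac1{28}\log^2L).
\end{equation}
Let $\cB_1$ be the set of primes exceeding $y$. For $j\ge2$, let $\cB_j$ consist of the integers $b=p_1^{\nu_1}\cdots p_j^{\nu_j}$, with $p_1>\dots>p_j$ and all $\nu_i\ge1$, such that
\[
b>y,\qquad b/p_j^{\nu_j}\le y,\qquad p_j^{\nu_j}\le y.
\]
Thus $\cB_j\subset(y,y^2]$ for $j\ge2$, and $\cB_j$ is empty for $j>L$. Put
\[
\cN_j=\{bm\le N:\ b\in\cB_j,\ P(m)<P^-(b)\},\qquad j\ge1,
\]
and let $\cN_0$ consist of the remaining positive integers up to $N$.

\begin{lemma}\label{lem:classes}
An integer in $\bigcup_{j\ge1}\cN_j$ determines $j$, $b$ and $m$. Moreover, $|\cN_0|\ll Ny^{-1/2}$, and $|\cN_j|\le N\Delta^{4j}$ for all $j\ge2$.
\end{lemma}

\begin{proof}
Multiply the exact prime power divisors of $n$, in decreasing order of the primes, until the product first exceeds $y$. This product must be $b$. An element of $\cN_0$ is either at most $y$ or divisible by some $p^\nu>y$ with $\nu\ge2$, which gives the first bound.

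If $j\ge2$, then $P(m)\le y^{1/(j-1)}$. For $X\ge z\ge2$, there are $O(X\exp(-\log X/(2\log z)))$ integers $m\le X$ with $P(m)\le z$, by \cite[Theorem~III.5.1]{Ten}. Since $N/b\ge N^{2/3}$, summing over $b\le y^2$ gives $|\cN_j|\ll NL\exp(-\frac13(j-1)\log^2L)$. It remains to use $j-1\ge j/2$.
\end{proof}

Let $\gamma$ be the multiplicative function with $\gamma(p)=p^{-1/2}$ and $\gamma(p^j)=p^{-\max\{1,\,j/(d+1)\}}$ for $j\ge2$. For a character $\chi$, let $\gamma(\chi)$ be the value of $\gamma$ at its conductor.

\begin{lemma}\label{lem:mixed}
For every character $\chi$ modulo $q$ and every $F\in\ZZ[X]$ of degree at most $d$,
\begin{equation}\label{eq:mixed}
\Big|\frac1{\varphi(q)}\sum_{a\bmod q}\chi(a)e(F(a)/q)\Big|\le C^{\omega(q)}\gamma(\chi).
\end{equation}
Moreover, summing over the primitive characters of conductor at most $Q$, where $Q\ge3$,
\begin{equation}\label{eq:gammasum}
\sum_\chi\gamma(\chi)^{2\rho}\ll(\log Q)^C,\qquad\sum_{\chi\ \mathrm{real}}\gamma(\chi)^2\ll\log Q.
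\end{equation}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may assume that $q$ is a power of $p$ and that $\chi$ has conductor $p^j$ with $j\ge1$. Drop the constant term of $F$ and cancel powers of $p$, so that the phase becomes $F/p^m$ with $m=0$ or with $F$ nonconstant modulo $p$. If $m<j$, the sum vanishes. Otherwise we may average modulo $p^m$. Cochrane and Zheng \cite{CZ} proved that, for any character modulo $p^m$ and any such $F$, the complete sum is $O_d(p^{m(1-1/(d+1))})$. This suffices when $p\le d$.

Let $p>d$. If $m=1$, Weil's bound $d\sqrt p$ applies. If $m\ge2$, then $\chi(1+p^{m-1}w)=e(\lambda w/p)$ for some integer $\lambda$. Replace $a$ by $a(1+p^{m-1}w)$ and average over $w$. Only those $a$ with $aF'(a)+\lambda\equiv0\pmod p$ remain, and they lie in at most $d$ classes modulo $p$. The average is therefore also $O(1/p)$. This proves \eqref{eq:mixed}.

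Since $2\rho\ge\max\{4,d+2\}$, the quantity $p^j\gamma(p^j)^{2\rho}$ is at most $1/p$ for $1\le j\le d+1$, and at most $p^{-j/(d+1)}$ for larger $j$. The first sum in \eqref{eq:gammasum} is thus at most $\prod_{p\le Q}(1+C/p)$. Each $q$ is the conductor of at most two real primitive characters. Such a $q$ is squarefree apart from a factor dividing $8$, so $\gamma(q)^2\ll1/q$.
\end{proof}

\begin{lemma}\label{lem:primes}
Fix $B,\eta>0$. Let $L$ be large, let $\chi$ have modulus at most $L^B$, and let $0\le\sigma\le1$ and $1\le z\le z'\le e^{2L}$.

\textup{(a)} If $|t|\le L^B$, and either $\chi$ is nonprincipal or $|t|\ge1$, then $\Re\sum_{p\le z}\chi(p)p^{-1-it}\le O(\log\log L)$.

\textup{(b)} If $|t|\le1$, then $\Re\sum_{z<p\le z'}p^{-1-\sigma-it}\le\log\min\{L,1/|t|\}+O(1)$.

\textup{(c)} If $\chi$ is nonprincipal, $|t|\le2$ and $z\ge\exp(L^\eta)$, then $\sum_{z<p\le z'}\chi(p)p^{-1-\sigma-it}\ll1/L$.

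\textup{(d)} For large $x$ and positive integers $r,Q\le x^{1/10}$, the interval $(x/(r+1),x/r]$ contains $\asymp x/(r^2\log x)$ primes. Each class modulo $Q$ contains $O(x/(\varphi(Q)r^2\log x))$ of them.
\end{lemma}

\begin{proof}
For $z\ge2$, the real part in (a) is $\log|\mathsf L(1+1/\log z+it,\chi)|+O(1)$, and this $L$-value is $O(\log^2L)$. In (b), estimate the primes up to $e^{1/|t|}$ trivially, and the others by the prime number theorem and partial summation. Part (c) follows from the Siegel--Walfisz theorem by partial summation. Part (d) follows from Ingham's prime number theorem for intervals $(X,X+X^{3/4}]$ \cite{Ingham} and from the Brun--Titchmarsh inequality.
\end{proof}

For odd $q$, let $\chi_q=(\frac{\cdot}{q})$ be the Jacobi symbol.

\begin{lemma}\label{lem:Lvalues}
Let $L$ be large, let $q\le L^3$ be odd and squarefree, and let $L^2\le Q\le L^3$ and $\sigma\ge0$. Then $\sum_{q'}\mathsf L(1+\sigma,\chi_q\chi_{q'})^4\ll Q$, where $q'\ne q$ runs over the odd squarefree integers up to $Q$.
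\end{lemma}

\begin{proof}
The character $\chi_q\chi_{q'}$ is nonprincipal, with modulus at most $L^6$. Hence the $L$-value is $\Sigma_1+\Sigma_2+O(1)$, where $\Sigma_1$ and $\Sigma_2$ are the parts of its series with $n\le L^{1/10}$ and with $L^{1/10}<n\le L^6$.

Expand $\Sigma_1^4$ and sum over all odd $q'\le Q$. If $n=n_1n_2n_3n_4$ is not a square, then $\sum_{q'}\chi_{q'}(n)\ll n$, so these terms contribute $O(L^{2/5})$. The squares contribute $O(Q)$.

For coefficients bounded by one, Heath-Brown \cite[Corollary~4]{HB} proved that
\[
\sum_{\substack{m\le Q\\m\ \mathrm{odd}}}\sum_{n\le T}a_mb_n\Big(\frac nm\Big)\ll_\varepsilon(QT)^{1+\varepsilon}(Q^{-1/2}+T^{-1/2}).
\]
A dyadic decomposition gives $\sum_{q'}|\Sigma_2|\ll QL^{-1/30}$. Since $\Sigma_2\ll\log L$, we obtain $\sum_{q'}\Sigma_2^4\ll Q$.
\end{proof}

\section{Proof of the upper bounds}\label{sec:upper}

We keep the notation \eqref{eq:param} and begin with three probabilistic lemmas. If $A,A'$ are $\FF_{p-}$-measurable, then
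\begin{equation}\label{eq:cov}
\E[\Re(f(p)A)\Re(f(p)A')\mid\FF_{p-}]=\tfrac12\Re(A\overline{A'}+\1_{\rm R}AA').
\end{equation}

\begin{lemma}\label{lem:exp}
Let $X=\sum_p\Re(f(p)A_p)$ be a finite sum with $\FF_{p-}$-measurable coefficients $A_p$, and let $V$ be the sum of the conditional variances of its terms. Then $\E e^{\lambda X-\lambda^2V/2}\le1$ for real $\lambda$, and $\PP(X\ge t,\ V\le v)\le e^{-t^2/(2v)}$ for $t,v>0$.
\end{lemma}

\begin{proof}
Comparing power series gives $\cosh a\le e^{a^2/2}$ and $\int_0^1e^{a\cos2\pi\theta}\dd\theta\le e^{a^2/4}$. Successive conditioning proves the first assertion. For the second, take $\lambda=t/v$.
\end{proof}

The next lemma is a hypercontractive inequality that allows conjugates. Let $w_k$ be the multiplicative function with $w_k(p^\nu)=4k\nu^2$.

\begin{lemma}\label{lem:hyper}
For real $k\ge2$ and finitely supported coefficients,
\[
\Big\|\sum_{(r,s)=1}c_{r,s}f(r)\overline{f(s)}\Big\|_k^2\le\sum_{(r,s)=1}|c_{r,s}|^2w_k(r)w_k(s).
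\]
Moreover, for $T\le2N$ and $\cN\subset[1,N]$,
\begin{equation}\label{eq:wsum}
\sum_{n\le T}w_k(n)^2\le TL^{Ck^2},\qquad\sum_{n\in\cN}w_k(n)\le(N|\cN|)^{1/2}L^{Ck^2}.
\end{equation}
\end{lemma}

\begin{proof}
If $\E[Z\mid X]=0$, then $\|X+Z\|_k^2\le\|X\|_k^2+(k-1)\|Z\|_k^2$. Indeed, the derivative of $t\mapsto\|X+tZ\|_k^2$ vanishes at $0$, and its second derivative is at most $2(k-1)\|Z\|_k^2$ by H\"older's inequality.

Fix a prime $p$ and write the sum as $T_0+\sum_{\nu\ge1}(f(p^\nu)T_\nu+\overline{f(p^\nu)}T_{-\nu})$, where no $T_\nu$ involves $p$. Its squared norm is at most
\[
\|T_0\|_k^2+k\Big(\sum_{\nu\ne0}\|T_\nu\|_k\Big)^2\le\|T_0\|_k^2+4k\sum_{\nu\ne0}\nu^2\|T_\nu\|_k^2.
\]
Induction on the number of primes gives the first assertion. The first sum in \eqref{eq:wsum} is at most $T\prod_{p\le T}(1+Ck^2/p)$, and the second bound follows by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:interp}
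Let $N$ and $1/\delta$ be powers of two, and let $|a_n|\le1$ be deterministic. Write $x_-$ for the largest multiple of $\delta N$ not exceeding $x$. Then
\[
\PP\Big(\sup_{0<x\le N}\Big|\sum_{x_-<n\le x}a_nf(n)\Big|>\sqrt N\Big)\ll\delta L^C.
\]
\end{lemma}

\begin{proof}
Each sum splits into at most $2L$ sums over dyadic intervals of length at most $\delta N$. There are $1/\delta'$ dyadic intervals of length $\delta'N$. By Lemma~\ref{lem:hyper}, the sum over each has eighth moment at most $\delta'^2N^4L^C$. Apply Markov's inequality at the level $\sqrt N/(2L)$ and sum over $\delta'\le\delta$.
\end{proof}

Fix an interval $I\subset(0,N]$, and write
\[
M(I,\alpha)=\sum_{n\in I}f(n)e(\alpha(n))=\sum_{j\ge0}S_j(\alpha),
\]
where $S_j$ is the part with $n\in\cN_j$. For $j\ge1$, define
\[
A_b(\alpha)=\sum_{\substack{bm\in I\\P(m)<P^-(b)}}f(m)e(\alpha(bm)),\qquad
\Gamma_j(\alpha,\alpha')=\sum_{b\in\cB_j}\iota(b)A_b(\alpha)\overline{A_b(\alpha')}.
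\]
Thus $S_1(\alpha)=\sum_{p>y}f(p)A_p(\alpha)$ is a martingale sum. In (R) we have $A_p(\alpha')=\overline{A_p(-\alpha')}$, so both terms of \eqref{eq:cov} can be expressed through $\Gamma_1$. Orthogonality and Lemma~\ref{lem:classes} give
\begin{equation}\label{eq:means}
\E\Gamma_1(\alpha,\alpha)=\sum_{n\in I\cap\cN_1}\iota(n)=\kappa|I|+o(N),\qquad\E\Gamma_j(\alpha,\alpha)\le N\Delta^{4j}\quad(j\ge2).
\end{equation}

Call $(\alpha,\alpha')$ \emph{$H$-separated} if $\alpha$, $\alpha'$ and all $r*\alpha-s*\alpha'$ with distinct $r,s\le H$ have height $h_N$ at least $H$. By Lemma~\ref{lem:height}(b), for $H\ge2$,
\begin{equation}\label{eq:selfsep}
h_N(\alpha)\ge H^{3d^2}\quad\Longrightarrow\quad(\alpha,\pm\alpha)\text{ are $H$-separated and }h_N(2\alpha)\ge H.
\end{equation}
The following concentration estimate is proved in Appendix~\ref{app:conc}.

\begin{proposition}\label{prop:conc}
There are $c_1,C_1>0$ with the following property. Let $N$ be large, $k\ge2$ and $L^{C_1k^2}\le H\le y$. If $(\alpha,\alpha')$ is $H$-separated, then for every $j\ge1$,
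\[
\|\Gamma_j(\alpha,\alpha')-\E\Gamma_j(\alpha,\alpha')\|_k\le NH^{-c_1}.
\]
If also $h_N(\alpha-\alpha')\ge H$, then $|\E\Gamma_1(\alpha,\alpha')|\le NH^{-c_1}$.
\end{proposition}

We deduce a Gaussian tail bound whose error is an arbitrary negative power of the height.

\begin{proposition}\label{prop:minor}
For every fixed $A\ge1$ there is $C_0=C_0(A,d)$ such that, uniformly for $L^{C_0}\le R\le N$, $h_N(\alpha)\ge R$ and intervals $I\subset(0,N]$,
\begin{equation}\label{eq:remainder}
\PP\big(|M(I,\alpha)-S_1(\alpha)|>2\sqrt N\big)\ll R^{-A}.
\end{equation}
In the same range, for fixed $\lambda\ge1$ and $0<\varepsilon<1$,
\begin{equation}\label{eq:tail}
\PP\big(|M(I,\alpha)|^2>\lambda(\kappa|I|+\varepsilon N)L\big)\ll N^{-\lambda-\varepsilon/2}+R^{-A}.
\end{equation}
\end{proposition}

\begin{proof}
{\sc Step 1.} Put $H=\min\{R^{1/(3d^2)},y\}$, and define $k$ by $H^k=R^{A'}$, where $A'$ is large in terms of $A$ and $d$. Either $k=3d^2A'$, or $H=y$ and $k\le A'\log^2L$. If $C_0$ and $N$ are large, every factor $L^{Ck^2}$ below is therefore at most an arbitrarily small fixed power of $H$. In particular, Proposition~\ref{prop:conc} applies to $(\alpha,\pm\alpha)$, by \eqref{eq:selfsep}. By Markov's inequality, a variable with $k$th moment norm at most $aH^{-c}$ exceeds $a$ in modulus with probability at most $R^{-cA'}\le R^{-A-1}$.

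Write $\Gamma_j=\Gamma_j(\alpha,\alpha)$. Lemmas~\ref{lem:classes} and~\ref{lem:hyper} give $\|S_0\|_k^2\le Ny^{-1/4}L^{Ck^2}$ and, for $j\ge2$,
\[
\|\Gamma_j\|_k\le\sum_{b\in\cB_j}\|A_b(\alpha)\|_{2k}^2\le\sum_{n\in\cN_j}w_{2k}(n)\le N\Delta^{2j}L^{Ck^2}.
\]
Taking the geometric mean with the bound of Proposition~\ref{prop:conc}, we get $\|\Gamma_j-\E\Gamma_j\|_k\le N\Delta^jH^{-c_1/3}$. There are at most $L\le R$ values of $j$. Hence, outside an event of probability $O(R^{-A})$,
\begin{equation}\label{eq:goodminor}
\begin{gathered}
|S_0|\le\sqrt N,\qquad\Gamma_j\le2N\Delta^j\quad(j\ge2),\\
\Gamma_1=\kappa|I|+o(N),\qquad\Gamma_1(\alpha,-\alpha)=o(N),
\end{gathered}
\end{equation}
where the terms $o(N)$ have deterministic uniform bounds.

\step2 Fix $j\ge2$. For $\omega(a)\le j$ and $0\le i\le j$, put
\[
T_a=\sum_{\substack{am\in I\cap\cN_j\\P(m)<P^-(a)}}f(m)e(\alpha(am)),\qquad Q_i=\sum_{\omega(a)=i}\iota(a)|T_a|^2.
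\]
Then $Q_0=|S_j|^2$ and $Q_j=\Gamma_j$. If $\omega(a)=i<j$, every $m$ in $T_a$ exceeds $1$, and so
\[
T_a=\sum_{p<P^-(a)}\ \sum_{1\le\nu\le2L}f(p^\nu)T_{ap^\nu}.
\]
Here $T_{ap^\nu}$ is $\FF_{p-}$-measurable. The vector $(\iota(a)T_a)_{\omega(a)=i}$ is thus the final value of a Hilbert space valued martingale indexed by $p$. By Cauchy--Schwarz, the squared length of its increment at $p$ is at most the predictable quantity
\[
c_p=2L\sum_{\omega(a)=i,\ P^-(a)>p}\ \sum_{\nu\ge1}\iota(ap^\nu)|T_{ap^\nu}|^2,
\]
and $\sum_pc_p=2LQ_{i+1}$.

Given $v>0$, stop this martingale just before the partial sums of $c_p$ exceed $2Lv$. Burkholder's square function inequality in Hilbert space \cite[Theorem~3.1]{Burk} bounds the $k'$th moment norm of the stopped martingale by $k'\sqrt{2Lv}$ for every $k'\ge2$. With $k'=L^2$, Markov's inequality gives
\[
\PP(Q_i>L^6v,\ Q_{i+1}\le v)\le e^{-L^2}.
\]
Apply this with $v=2N\Delta^jL^{6(j-i-1)}$, for all $i<j\le L$. On the event \eqref{eq:goodminor}, apart from a further event of probability at most $L^2e^{-L^2}$, we obtain
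\[
\sum_{j\ge2}|S_j|\le\sqrt{2N}\sum_{j\ge2}(L^6\Delta)^{j/2}\le\sqrt N.
\]
This proves \eqref{eq:remainder}.

\step3 Let $|\zeta|=1$. By \eqref{eq:cov} and \eqref{eq:goodminor}, the martingale $\Re(\zeta S_1)$ has predictable quadratic variation $\frac12\kappa|I|+o(N)$. Given $\varepsilon'>0$, there is a fixed finite set of $\zeta$ such that $\max_\zeta\Re(\zeta S_1)\ge(1-\varepsilon')|S_1|$. By \eqref{eq:remainder} and Lemma~\ref{lem:exp}, the probability in \eqref{eq:tail} is
\[
\ll R^{-A}+\exp\Big(-(1-3\varepsilon')\,\frac{\lambda(\kappa|I|+\varepsilon N)}{\kappa|I|+o(N)}\,L\Big).
\]
Since $\kappa|I|\le N$, the fraction is at least $\lambda+\varepsilon-o(1)$. Take $\varepsilon'$ small.
\end{proof}

Phases of small height are covered by the next proposition, which is proved in Appendix~\ref{app:major}.

\begin{proposition}\label{prop:major}
Fix an integer $B\ge1$ and $0<\varepsilon<1/2$. Let $\mathcal T$ be a deterministic set of at most $(\log Y)^B$ pairs $(x,\alpha)$ with $\sqrt Y\le x\le Y^2$ and $h_x(\alpha)\le(\log Y)^B$. With probability $1-O((\log Y)^{-\varepsilon})$,
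\[
|M(x,\alpha)|^2\le x(\log Y)^{\beta+5\varepsilon}\qquad\text{for all }(x,\alpha)\in\mathcal T.
\]
\end{proposition}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:poly}]
Fix a large power of two $K$, and put $\varepsilon=1/K$. For $N$ a power of two, let $\cG_N$ be the set of $\alpha$ with $KN^i\alpha_i\in\ZZ$ for all $i$. If $x\le N$, then $M(x,\alpha)$ has degree at most $N^i$ in $\alpha_i$. Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
(1-\pi d\varepsilon)M_d^*(x)\le\max_{\alpha\in\cG_N}|M(x,\alpha)|.
\end{equation}

\step1 Take $A=2D+6$ in Proposition~\ref{prop:minor}. For each power of two $R\in[L^{C_0},N]$, consider the $\alpha\in\cG_N$ with $R\le\min\{h_N(\alpha),N\}<2R$. By Lemma~\ref{lem:height}(c), there are $O(\min\{N^D,R^{D+1}\})$ of them.

Put $\delta=R^{-D-3}$. For $x\le N$, let $x_-$ be as in Lemma~\ref{lem:interp}, and let $x_0$ be the largest multiple of $\varepsilon N$ not exceeding $x_-$. We apply \eqref{eq:tail} with $\lambda=D$ to the $O(1)$ intervals $(0,x_0]$. We apply it with $\lambda=D+1$ to the intervals $(x_0,x_-]$, which give at most $\min\{N,R^{D+3}\}$ different nonempty sums. We apply Lemma~\ref{lem:interp} to $(x_-,x]$. The total failure probability for this $R$ is $O(N^{-\varepsilon/2}+R^{-2}L^C)$.

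After enlarging $C_0$, the sum over $R$ is $O(L^{-2})$, which is summable over powers of two $N$. By the Borel--Cantelli lemma, almost surely for all large $N$,
\begin{equation}\label{eq:minorfinal}
|M(x,\alpha)|\le\sqrt{\kappa Dx\log N}+C\sqrt{\varepsilon N\log N}
\end{equation}
for all $x\le N$ and all $\alpha\in\cG_N$ with $h_N(\alpha)\ge2(\log N)^{C_0}$.

\step2 Let $Y=\exp(2^r)$. There are $(\log Y)^{O(1)}$ pairs $(N,\alpha)$ with $N\in[Y,Y^2]$ a power of two, $\alpha\in\cG_N$ and $h_N(\alpha)<2(\log N)^{C_0}$. Apply Lemma~\ref{lem:interp} to each of them, with $1/\delta$ a large fixed power of $\log Y$. Then apply Proposition~\ref{prop:major} to all the pairs $(x_-,\alpha)$ with $N/2\le x_-\le N$. The failure probability is $O(2^{-\varepsilon r})$. Hence, almost surely for all large $N$,
\begin{equation}\label{eq:majorfinal}
|M(x,\alpha)|\le2\sqrt N(\log N)^{(\beta+5\varepsilon)/2}
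\end{equation}
for all $x\in(N/2,N]$ and all the remaining $\alpha\in\cG_N$.

\step3 Insert \eqref{eq:minorfinal} and \eqref{eq:majorfinal} into \eqref{eq:bernstein}, and let $K\to\infty$. If $d\le3$, then $\beta<1$ and \eqref{eq:minorfinal} dominates. If $d\ge4$, then $\beta/2=d^2/(4d+8)>1/2$ and \eqref{eq:majorfinal} dominates.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

\subsection{The Gaussian lower bound}

\begin{proof}[Proof of the lower bound in \eqref{eq:low}]
Fix a small $\varepsilon$ with $1/\varepsilon$ a power of two. Let $N$ be a large power of two, with the notation \eqref{eq:param}.

\step1 Put $R=N^{1/(2d+2)}$ and $m=\lfloor N^{D-\varepsilon}\rfloor$. We choose $\alpha^{(1)},\dots,\alpha^{(m)}$ of height at least $R$ such that
\[
h_N(r*\alpha^{(i)}\pm s*\alpha^{(j)})\ge y\qquad(i\ne j,\ 1\le r,s\le y).
\]
They can be chosen one at a time. Indeed, $\alpha\mapsto r*\alpha$ preserves Haar measure, so by Lemma~\ref{lem:height}(c) the excluded set always has measure $O((R^{d+1}+my^{d+3})N^{-D})=o(1)$.

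Fix a multiple $x_0\in[N/2,N]$ of $\varepsilon N$ and take $I=(0,x_0]$. Put
\[
X_i=\Re S_1(\alpha^{(i)}),\qquad\sigma^2=\frac12\sum_{n\in I\cap\cN_1}\iota(n)\sim\frac{\kappa x_0}2,
\]
and let $V_{ij}$ be the predictable covariation of $X_i$ and $X_j$. Let $G$ be the event that, for all $i,j\le m$ and all $p>y$,
\[
|V_{ij}-\sigma^2\1_{i=j}|\le Ny^{-c_1/2},\qquad|A_p(\alpha^{(i)})|^2\le Ny^{-1/2},\qquad|M(x_0,\alpha^{(i)})-S_1(\alpha^{(i)})|\le2\sqrt N.
\]
Then $\PP(G^c)\ll N^{-A}$ for every fixed $A$. For the first condition, use \eqref{eq:cov}, \eqref{eq:selfsep} and Proposition~\ref{prop:conc} with $H=y$ and $k=\log^3L$, noting that $y^k=N^{\log L}$. For the second, use $\|A_p\|_k^2\le(N/y)L^{Ck^2}$ with the same $k$. For the third, use \eqref{eq:remainder}.

\step2 Define $\lambda>0$ by $\lambda^2\sigma^2/2=(D-2\varepsilon)L$. We claim that, for $i\ne j$ and $|t|,|t'|\le2\lambda$,
\begin{equation}\label{eq:laplace}
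\E[e^{tX_i+t'X_j}\1_G]=e^{(t^2+t'^2)\sigma^2/2}(1+O(y^{-c})).
\end{equation}
Stop the martingale $tX_i+t'X_j$ just before a coefficient violates the second condition in $G$, or its predictable quadratic variation exceeds $17DL$. This rule is predictable, and it does not stop on $G$. Let $d_p$ be the stopped increments, and put $Z=\prod_pe^{d_p}/\E[e^{d_p}\mid\FF_{p-}]$. Then $\E Z=1$, and $\E Z^2\le\E e^{2\sum d_p}\le N^{34D}$ by Lemma~\ref{lem:exp}. Cauchy--Schwarz gives $\E[Z\1_G]=1+O(1/N)$. Since $|d_p|\ll L^{1/2}y^{-1/4}$,
\[
\log\E[e^{d_p}\mid\FF_{p-}]=\tfrac12\E[d_p^2\mid\FF_{p-}]\,(1+O(y^{-1/5})).
\]
On $G$, the sum of these logarithms is $(t^2+t'^2)\sigma^2/2+O(y^{-c})$. This proves \eqref{eq:laplace}.

\step3 Put $\eta=\varepsilon/(4D)$ and
\[
W_i=e^{\lambda X_i-\lambda^2\sigma^2/2}\,\1_G\,\1\{|X_i-\lambda\sigma^2|\le\eta\lambda\sigma^2\}.
\]
By \eqref{eq:laplace} with $t=(1\pm\eta)\lambda$ and $t'=0$, the last indicator reduces the mean by $O(e^{-\eta^2\lambda^2\sigma^2/2})$, which is a negative power of $N$. Therefore
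\[
\E W_i=1+O(y^{-c}),\qquad\E W_iW_j\le1+O(y^{-c})\quad(i\ne j),\qquad W_i\le N^{D-3\varepsilon/2}.
\]
The average of the $W_i$ has variance $O(y^{-c})$. With probability $1-O(y^{-c})$, some $W_i$ is thus positive. For this $i$,
\[
|M(x_0,\alpha^{(i)})|\ge(1-\eta)\lambda\sigma^2-2\sqrt N\ge(1-C\varepsilon)\sqrt{\kappa Dx_0L}.
\]

Now apply \eqref{eq:tail} with exponent $D+1$ and large $A$. With probability $1-O(N^{-\varepsilon/2})$, we have $|M((x_0,x],\alpha^{(i)})|\le C\sqrt{\varepsilon NL}$ for all $i$ and all $x_0\le x\le\min\{x_0+\varepsilon N,N\}$. The failure probabilities are summable over $x_0$ and $N$. Hence, almost surely,
\[
\liminf_{x\to\infty}\frac{M_d^*(x)}{\sqrt{\kappa Dx\log x}}\ge1-C\sqrt\varepsilon.
\]
Let $\varepsilon\to0$. Together with Section~\ref{sec:upper}, this proves \eqref{eq:low} and Theorem~\ref{thm:linear}.
\end{proof}

\subsection{Degrees at least four}

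Write $E_p(z)=\sum_{\nu\ge0}f(p^\nu)z^\nu$. This equals $1+f(p)z$ in (R) and $(1-f(p)z)^{-1}$ in (S).

\begin{lemma}\label{lem:euler}
For fixed real $a_1,\dots,a_k$, uniformly for $|z_i|\le p^{-1/2}$,
\[
\log\E\prod_i|E_p(z_i)|^{2a_i}=\Big|\sum_ia_iz_i\Big|^2+\1_{\rm R}\Re\Big(\Big(\sum_ia_iz_i\Big)^2-\sum_ia_iz_i^2\Big)+O(p^{-3/2}).
\]
\end{lemma}

\begin{proof}
We have $\log|E_p(z)|^2=2\Re(f(p)z)\mp\Re(f(p)^2z^2)+O(|z|^3)$, with the minus sign in (R). Expand the exponential to second order, and use \eqref{eq:cov} and $\E f(p)^2=\1_{\rm R}$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:high}]
Here $2\rho=d+2\ge6$. Fix a small $\varepsilon>0$, on which the constants $c$ may depend. Put
\[
Y=\exp(2^r),\qquad L=\log Y,\qquad H=L^{(\rho^2-1)/(2\rho)+\varepsilon},\qquad m=\lceil\log^2L\rceil.
\]
Consider the primitive characters modulo $\ell^{d+1}$, for all primes $\ell\in(H,2H]$. None of them is real. Let $\cX$ contain one character from each conjugate pair. Since $|\cX|=H^{2\rho+o(1)}$, we can split $\cX$ into $2m$ families, each of size at least $L^{\rho^2-1+5\varepsilon}$. Write $M_\chi(x)=\sum_{n\le x}f(n)\chi(n)$.

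\step1 Let $\chi$ have modulus $\ell^{d+1}$. As $\ell>d+1$, the $\ell$-adic logarithm of $1+\ell w$ agrees modulo $\ell^{d+1}$ with its Taylor polynomial of degree $d$. Hence $\chi(1+\ell w)$ is a polynomial phase of degree at most $d$ in $w$. This is Postnikov's formula \cite{Post}. It follows that on each reduced class modulo $\ell$, the character $\chi(n)$ equals $e(\alpha(n))$ times a constant of modulus one, for some $\alpha\in\TT^d$. The indicator of the class is an average of linear phases. Therefore
\begin{equation}\label{eq:postnikov}
M_d^*(x)\ge\frac1{2H}\max_{\chi\in\cX}|M_\chi(x)|.
\end{equation}

\step2 Put $\sigma=L^{-1}\log^2L$, $\eta=\varepsilon/(3\rho)$ and $z=\exp(L^\eta)$. For $\chi\in\cX$ and $0\le t\le1$, write
\[
F(\chi,t)=\prod_{p\le Y}E_p(\chi(p)p^{-1/2-\sigma-it})=F^-(\chi,t)F^+(\chi,t),
\]
where $F^-$ contains the primes $p\le z$. Let $\Lambda=\exp\sum_{z<p\le Y}p^{-1-2\sigma}=L^{1-\eta+o(1)}$. For distinct $\chi,\chi'\in\cX$, the characters $\chi^2$, $\chi\chi'$ and $\chi\overline{\chi'}$ are nonprincipal. Lemmas~\ref{lem:euler} and~\ref{lem:primes}(b,c) give, for fixed real $a$,
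\begin{gather*}
\E|F^+(\chi,t)|^{2a}=\Lambda^{a^2}(1+O(1/L)),\qquad\E|F^-(\chi,t)|^{-2}\ll L^{3\eta},\\
\E|F^+(\chi,t)F^+(\chi',t')|^{2\rho}=\Lambda^{2\rho^2}(1+O(1/L)),\\
\E|F^+(\chi,t)F^+(\chi,t')|^{\rho}\ll L^{\rho^2/2}\min\{L,|t-t'|^{-1}\}^{\rho^2/2}.
\end{gather*}
Define
\[
Z(\chi,t)=\Lambda^{-\rho^2}|F^+|^{2\rho}\,\1\{\Lambda^{\rho-\eta}\le|F^+|\le\Lambda^{\rho+\eta}\}\,\1\{|F^-|\ge L^{-2\eta}\}.
\]
Taking $a=\rho\pm\eta$ shows that the first indicator reduces the mean by $O(\Lambda^{-\eta^2})$. The second indicator is independent of $F^+$ and vanishes with probability $O(L^{-\eta})$. Thus $\E Z=1+O(L^{-c})$. For $\chi\ne\chi'$ we have $\E Z(\chi,t)Z(\chi',t')\le1+O(1/L)$. Also $Z\le\Lambda^{\rho\eta}|F^+|^\rho$ and $\rho^2/2>1$, so
\[
\E\Big(\int_0^1Z(\chi,t)\dd t\Big)^2\ll L^{\rho^2-1+2\rho\eta}.
\]

The average of $\int_0^1Z\dd t$ over any one family therefore has variance $O(L^{-c})$. It is positive with probability $1-O(L^{-c})$. In that case the family contains a character with
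\begin{equation}\label{eq:bigF}
\max_{0\le t\le1}|F(\chi,t)|\ge\Lambda^{\rho-\eta}L^{-2\eta}\ge L^{\rho-\varepsilon}.
\end{equation}
Apply Markov's inequality to the number of families that fail. With probability $1-O(L^{-c})$, at least $m$ characters satisfy \eqref{eq:bigF}.

\step3 Let $\Psi_\chi(u)$ be the part of $M_\chi(u)$ with $P(n)\le Y$, and put $U=\lfloor Y^{1/20}\rfloor$. Partial summation gives
\[
\max_{0\le t\le1}|F(\chi,t)|\le2\int_1^\infty|\Psi_\chi(u)|u^{-3/2-\sigma}\dd u.
\]
The integral over $u>U$ has mean at most $U^{-\sigma}/\sigma$, which is smaller than any power of $1/L$. With probability $1-O(1/L)$, it is at most $1$ for all $\chi\in\cX$. Apply Cauchy--Schwarz on $[1,U]$, where $\Psi_\chi=M_\chi$. We find that, with probability $1-O(L^{-c})$, at least $m$ characters in $\cX$ satisfy
\begin{equation}\label{eq:energy}
\cE_\chi:=\int_1^U|M_\chi(u)|^2\frac{\dd u}{u^2}=\sum_{n<U}\frac{|M_\chi(n)|^2}{n(n+1)}\ge L^{2\rho-1-3\varepsilon}.
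\end{equation}
This event belongs to $\FF_U$. On it, let $\cX'$ consist of the first $m$ such characters in a fixed ordering.

\step4 Fix $x\in[\sqrt Y,Y^2]$, and condition on $\FF_{x/U}$ within this event. Then $M_\chi(x)$ is a constant plus $\sum_{x/U<p\le x}f(p)v_\chi(p)$, where $v_\chi(p)=\chi(p)M_\chi(x/p)$. By Lemma~\ref{lem:primes}(d), the Euclidean length of $v_\chi$ satisfies
\begin{equation}\label{eq:condvar}
|v_\chi|^2\asymp x\cE_\chi/L.
\end{equation}
The characters of $\cX'$ have a common modulus $Q\le\exp(O(\log^3L))$. The last assertion of Lemma~\ref{lem:primes}(d) and orthogonality modulo $Q$ give, for all complex $\xi_\chi$,
\[
\Big|\sum_{\chi\in\cX'}\xi_\chi v_\chi\Big|^2\ll\sum_{n<U}\frac x{n^2L}\sum_{\chi\in\cX'}|\xi_\chi M_\chi(n)|^2\ll\sum_{\chi\in\cX'}|\xi_\chi|^2|v_\chi|^2.
\]
So the matrix with rows $v_\chi/|v_\chi|$ has bounded operator norm. Consequently
\[
\Phi=\Big(\sum_{\chi\in\cX'}|M_\chi(x)|^2/|v_\chi|^2\Big)^{1/2}
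\]
is a convex $O(1)$-Lipschitz function of the remaining $f(p)$. Its conditional second moment is at least $m$.

Talagrand's inequality for convex Lipschitz functions of independent bounded complex variables \cite[Theorem~2.1.13]{Tao} shows that $\Phi$ deviates from its mean by more than $t$ with probability $O(e^{-ct^2})$. Hence $\Phi^2\ge m/4$ with conditional probability $1-O(e^{-cm})$. In that case \eqref{eq:energy} and \eqref{eq:condvar} give
\begin{equation}\label{eq:bigchi}
\max_{\chi\in\cX}|M_\chi(x)|^2\gg xL^{2\rho-2-3\varepsilon}.
\end{equation}

\step5 Apply Lemma~\ref{lem:interp} to all $\chi\in\cX$ and all powers of two $N\in[Y,Y^2]$, with $1/\delta$ a large fixed power of $L$. Apply Step~4 to the $L^{O(1)}$ resulting points $x_-\in[N/2,N]$. With probability $1-O(L^{-c})$, the bound \eqref{eq:bigchi} then holds for every $x$ in all these intervals. Since $L=2^r$, the Borel--Cantelli lemma applies. By \eqref{eq:postnikov}, almost surely $M_d^*(x)^2\gg x(\log x)^{\beta-5\varepsilon}$ for all large $x$, because $2\rho-2-(\rho^2-1)/\rho=\beta$. Let $\varepsilon\to0$.
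\end{proof}

\section{Completely multiplicative signs}\label{sec:extended}

\begin{proof}[Proof of Theorem~\ref{thm:extended}]
Let $f=\mu^2g$, which follows the model (R). If $n=k^2m$ with $m$ squarefree, then $g(n)=f(m)$. The maximum for $g$ is thus at most $\sum_{k\le\sqrt x}M_1^*(x/k^2)$, and the almost sure upper bound follows from Theorem~\ref{thm:linear}.

For the lower bound, fix $\lambda\ge1$ and a large constant $K$. Implied constants in Steps 1--3 are absolute, provided that $x$ is large in terms of $\lambda$ and $K$. Put $L=\log x$ and $\sigma=K/L$. Let $\cQ$ be the set of odd squarefree $q$ with
\[
L^2<q\le L^2e^{\sqrt{\log L}},\qquad\sum_{a\mid q}a^{-1/2}\le100.
\]
The divisor sum has mean at most $\zeta(3/2)$ on every initial interval. Hence $\cQ$ has positive density in each dyadic part of this range, and $\sum_{q\in\cQ}1/q\asymp\sqrt{\log L}$. Define
\[
v=\sum_{p\le x}p^{-1-2\sigma}=\log(L/K)+O(1),\qquad X_q=\sum_{p\le x}g(p)\chi_q(p)p^{-1/2-\sigma}.
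\]
Define $b_q$ by $e^{2b_q}=\lambda qL^2$, and let $\mathcal A_q$ be the event $\{b_q\le X_q\le b_q+1\}$.

\step1 Since $\sum_{p\mid q}1/p\ll1$, we have $\E e^{2X_q}\asymp e^{2v}$. Under the measure with density proportional to $e^{2X_q}$, the signs remain independent. Under this measure $X_q$ has mean $2v+O(1)$ and variance $v+O(1)$, and the third absolute moments of its terms have bounded sum. Also $|b_q-2v|\le\sqrt{\log L}$. The Berry--Esseen theorem, whose error here is $O((\log L)^{-3/2})$, shows that $\mathcal A_q$ has tilted probability $\asymp(\log L)^{-1/2}$. Therefore
\begin{equation}\label{eq:onepoint}
\PP(\mathcal A_q)\asymp\frac1{K^2\lambda q\sqrt{\log L}},\qquad\sum_{q\in\cQ}\PP(\mathcal A_q)\asymp\frac1{K^2\lambda}.
\end{equation}

\step2 Let $q\ne q'$ belong to $\cQ$. From $\cosh a\le e^{a^2/2}$ we get
\[
\E e^{2X_q+2X_{q'}}\ll e^{4v}\,\mathsf L(1+2\sigma,\chi_q\chi_{q'})^4.
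\]
Tilt by $e^{2X_q+2X_{q'}}$, and condition on the signs at the primes dividing $qq'$. The variables $X_q+X_{q'}$ and $X_q-X_{q'}$ are then independent, because they involve the primes with $\chi_q\chi_{q'}(p)=1$ and with $\chi_q\chi_{q'}(p)=-1$ respectively. Each has variance $\gg\log L$, by Lemma~\ref{lem:primes}(c) with $\eta=1/2$. On $\mathcal A_q\cap\mathcal A_{q'}$, each lies in a given interval of length $2$. Two applications of the Berry--Esseen theorem give
\[
\PP(\mathcal A_q\cap\mathcal A_{q'})\ll\frac{\mathsf L(1+2\sigma,\chi_q\chi_{q'})^4}{K^4\lambda^2qq'\log L}.
\]
By Lemma~\ref{lem:Lvalues}, applied in dyadic ranges of $q'$, the sum over all pairs is $O(K^{-4}\lambda^{-2})$. For large $K$, Bonferroni's inequality and \eqref{eq:onepoint} yield
\begin{equation}\label{eq:union}
\PP\Big(\bigcup_{q\in\cQ}\mathcal A_q\Big)\gg\frac1{K^2\lambda}.
\end{equation}

\step3 Put $U=\lfloor x^{1/10}\rfloor$ and
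\[
\Psi_q(u)=\sum_{\substack{n\le u\\P(n)\le x}}g(n)\chi_q(n),\qquad\cE_q=\int_1^U\frac{\Psi_q(u)^2}{u^2}\dd u,\qquad T_q=\int_U^\infty\frac{\Psi_q(u)^2}{u^{2+\sigma}}\dd u.
\]
Partial summation and Cauchy--Schwarz give
\[
e^{2X_q+v}\asymp\prod_{p\le x}\Big(1-\frac{g(p)\chi_q(p)}{p^{1/2+\sigma}}\Big)^{-2}\le\Big(\int_1^\infty\frac{|\Psi_q(u)|}{u^{3/2+\sigma}}\dd u\Big)^2\le\frac{\cE_q+T_q}\sigma.
\]
Since $e^v\asymp1/\sigma$, there is an absolute $c_0>0$ such that $\cE_q+T_q\ge2c_0\lambda qL^2$ on $\mathcal A_q$.

The function $g\chi_q$ has the same law as $g$ restricted to the integers coprime to $q$. So $\Psi_q$ has the same law as $u\mapsto\sum_{a\mid q}\mu(a)g(a)\Psi_1(u/a)$. By Minkowski's inequality and the definition of $\cQ$, the variable $T_q$ is stochastically dominated by
\[
T=10^4\int_{\sqrt U}^\infty\Psi_1(u)^2u^{-2-\sigma}\dd u.
\]
Counting pairs whose product is a square gives $\E\Psi_1(u)^2\le u(1+\log u)$. Thus $\E T\ll L^2e^{-K/30}$, and
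\[
\sum_{q\in\cQ}\PP(T_q>c_0\lambda qL^2)\le\sum_{q\ge1}\PP(T>c_0\lambda qL^2)\le\frac{\E T}{c_0\lambda L^2}\ll\frac{e^{-K/30}}\lambda.
\]
Fix an absolute $K$ so large that this is at most half the lower bound in \eqref{eq:union}. With probability $\gg1/\lambda$, some $q\in\cQ$ then satisfies $\cE_q\ge c_0\lambda qL^2$.

\step4 This last event belongs to $\FF_U$. On it, take the least such $q$ and condition on $\FF_{x/U}$. Then $\Psi_q(x)$ is a constant plus
\[
\sum_{x/U<p\le x}g(p)\chi_q(p)\Psi_q(x/p).
\]
By Lemma~\ref{lem:primes}(d), its conditional variance is $\asymp x\cE_q/L\gg\lambda qxL$. Its conditional fourth moment is at most three times the square of its conditional second moment. By the Paley--Zygmund inequality, $\Psi_q(x)^2\gg\lambda qxL$ with conditional probability at least $1/12$.

Finally, $\chi_q$ is primitive, so its Gauss sum has modulus $\sqrt q$ and
\[
\sqrt q\,|\Psi_q(x)|=\Big|\sum_{a\bmod q}\chi_q(a)\sum_{n\le x}g(n)e(an/q)\Big|\le q\max_\theta\Big|\sum_{n\le x}g(n)e(n\theta)\Big|.
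\]
The squared maximum is thus $\gg\lambda xL$ with probability $\gg1/\lambda$. Multiplying $\lambda$ by a suitable absolute constant completes the proof.
\end{proof}

\appendix

\section{Large heights: proof of Proposition~\ref{prop:conc}}\label{app:conc}

{\sc Step 1.} Expand $\Gamma_j(\alpha,\alpha')$ as a sum over $b,m,m'$. Write $m=m_0r$ and $m'=m_0s$ with $(r,s)=1$, and put $\ell=bm_0$. By Lemma~\ref{lem:classes}, the integer $\ell\in\cN_j$ determines $b$ and $m_0$. Put $p(\ell)=P^-(b)$. In both models,
\[
\iota(b)f(m)\overline{f(m')}=\iota(r\ell)\iota(s\ell)f(r)\overline{f(s)}.
\]
Hence
\[
\Gamma_j(\alpha,\alpha')=\sum_{(r,s)=1}C(r,s)f(r)\overline{f(s)},\qquad C(r,s)=\sum_{\ell\in\cN_j}K_\alpha(r,\ell)\overline{K_{\alpha'}(s,\ell)},
\]
where
\[
K_\alpha(r,\ell)=\iota(r\ell)\,\1\{r\ell\in I,\ P(r)<p(\ell)\}\,e(\alpha(r\ell)).
\]
The expectation is $C(1,1)$. By Lemma~\ref{lem:hyper}, the first assertion will follow, for large $C_1$, from
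\begin{equation}\label{eq:target}
\sum_{(r,s)=1,\ rs>1}|C(r,s)|^2w_k(r)w_k(s)\le N^2H^{-c}L^{Ck^2}.
\end{equation}

\step2 Let $E=H^{c_2}$, with $c_2>0$ small. Suppose that $r,s\le E$ are coprime and that $\alpha''=r*\alpha-s*\alpha'$ has height at least $H$. We show that
\begin{equation}\label{eq:smallrs}
C(r,s)\ll NE^{-1}L^C.
\end{equation}
We may assume that $\iota(rs)=1$. The function $\iota'(\ell)=\iota(r\ell)\iota(s\ell)$ is then multiplicative: it equals $1$ in (S) and $\mu^2(\ell)\1_{(\ell,rs)=1}$ in (R). For some interval $I'\subset(0,N]$,
\[
C(r,s)=\sum_{\substack{\ell\in\cN_j\cap I'\\p(\ell)>P(rs)}}\iota'(\ell)e(\alpha''(\ell)).
\]

If $j\ge2$, write $\ell=bm_0$ and split the range $y<b\le y^2$ into dyadic parts $(B,2B]$. The variables are linked only by $P(m_0)<P^-(b)$ and by the two inequalities expressing $bm_0\in I'$. Lemma~\ref{lem:weyl}(b), with $U=2B\ge H$ and $V=N/B\ge H$, bounds the whole sum by $O(NH^{-c}L^C)$. The same bound holds without the condition $p(\ell)>P(rs)$.

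If $j=1$, that condition is automatic, because $p(\ell)>y\ge E$. We add the sums over all the other classes, using the preceding bound and $|\cN_0|\ll Ny^{-1/2}$. It remains to estimate $\sum_{\ell\in I'}\iota'(\ell)e(\alpha''(\ell))$. In (S), Lemma~\ref{lem:weyl}(a) applies directly. In (R), write
\[
\iota'(\ell)=\sum_{a^2\mid\ell}\mu(a)\sum_{a'\mid(\ell,rs)}\mu(a').
\]
The terms with $a>E$ contribute $O(N/E)$. There are at most $E^3$ other pairs $(a,a')$. Each gives a Weyl sum with phase $n*\alpha''$, where $n=\operatorname{lcm}(a^2,a')\le E^4$. By Lemma~\ref{lem:height}(b), this phase has height at least $HE^{-4d^2}$. These terms contribute $O(NE^3(HE^{-4d^2})^{-c})$, which proves \eqref{eq:smallrs} when $c_2$ is small.

The case $r=s=1$ of \eqref{eq:smallrs} gives the second assertion of the proposition. By \eqref{eq:smallrs} and \eqref{eq:wsum}, the pairs with $r,s\le\sqrt E$ contribute at most $N^2E^{-1}L^{Ck^2}$ to \eqref{eq:target}.

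\step3 The other pairs lie in $O(L)$ ranges $T<\max\{r,s\}\le2T$ with $T\ge\sqrt E$. By symmetry we may suppose that $r>T$. Then $y<\ell\le N/T$, so we may also suppose that $N/T>y$.

For fixed $s$, the sum $\sum_{T<r\le2T}|C(r,s)|$ has the form $\sum_{r,\ell}\xi_r\zeta_\ell K_\alpha(r,\ell)$ with $|\xi_r|,|\zeta_\ell|\le1$. The kernel $K_\alpha$ involves three order conditions and, in (R), the condition $(r,\ell)=1$. Lemma~\ref{lem:weyl}(b), with $U=2T$ and $V=N/T$, bounds this sum by $O(NE^{-c}L^C)$. Also $|C(r,s)|\le N/T$. Summing over $s\le2T$, we obtain
\[
\sum_{r,s}|C(r,s)|^4\ll N^4T^{-2}E^{-c}L^C.
\]
By Cauchy--Schwarz and \eqref{eq:wsum}, this range contributes to \eqref{eq:target} at most
\[
\Big(\sum_{r,s}|C(r,s)|^4\Big)^{1/2}\sum_{n\le2T}w_k(n)^2\le N^2E^{-c/2}L^{Ck^2}.
\]
This proves \eqref{eq:target}.\qed

\section{Small heights: proof of Proposition~\ref{prop:major}}\label{app:major}

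In this appendix $L=\log Y$ and $y=\exp(L/\log^2L)$. Call an event \emph{negligible} if its probability is $O(L^{-B-1})$. We may discard a bounded number of negligible events for each pair in $\mathcal T$. All factors $L^{o(1)}$ are deterministic and uniform over $\mathcal T$.

Fix $(x,\alpha)\in\mathcal T$. Write $\alpha_i=a_i/q+\theta_ix^{-i}$, with $q\le L^B$ and $|\theta_i|\le L^B$. Then $e(\alpha(n))\1_{n\le x}=\psi(n)\phi(n/x)$, where
\[
\psi(n)=e\Big(\sum_ia_in^i/q\Big),\qquad\phi(v)=e\Big(\sum_i\theta_iv^i\Big)\1_{0<v\le1}.
\]

\step1 We reduce the problem to a smoothed quadratic variation. By the bound for smooth numbers used in Lemma~\ref{lem:classes}, there are $O(xL^{-B-1})$ integers $n\le x$ with $P(n)\le y$ or $P(n)^2\mid n$. By Chebyshev's inequality, they contribute at most $\sqrt x$ to $|M(x,\alpha)|$ outside a negligible event. The rest of the sum is $\sum_{y<p\le x}f(p)A_p$, where
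\[
A_p=\sum_{P(m)<p}f(m)\psi(pm)\phi(pm/x).
\]
By Lemma~\ref{lem:exp}, applied to real and imaginary parts, it suffices to show that with probability $1-O(L^{-\varepsilon})$,
\begin{equation}\label{eq:Vgoal}
V:=\sum_{y<p\le x}|A_p|^2\le xL^{\beta+4\varepsilon}\qquad\text{for all pairs in }\mathcal T.
\end{equation}

For $z\ge1$, $u>0$ and $(a,q)=1$, put
\[
\Psi_z(a,u)=\sum_{P(m)\le z}f(m)\psi(am)\phi(um/x),\qquad\xi_z(u)=\frac1{\varphi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}|\Psi_z(a,u)|^2.
\]
For fixed $a$ and $u$, the process $\Psi_z(a,u)$ is a martingale in $z$. It vanishes when $u>x$.

Let $\delta=L^{-3B-2}$ and $p\le u\le(1+\delta)p$. The difference $A_p-\Psi_u(p,u)$ has three sources. First, the coefficients of the common terms change by $O(\delta L^B)$. Second, the terms with $x/u<m\le x/p$ and $P(m)<p$ are lost. Over all $p$, these correspond to distinct integers $pm\in(x/(1+\delta),x]$. Third, at most $(x/p)(\delta+1/p)$ terms with $p\le P(m)\le u$ are added. By orthogonality,
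\[
\E\sum_{y<p\le x}\frac1{\delta p}\int_p^{(1+\delta)p}|A_p-\Psi_u(p,u)|^2\dd u\ll\delta xL^{2B+1}=xL^{-B-1}.
\]
For $u>y$, the Brun--Titchmarsh inequality bounds the sum of $1/(\delta p)$ over the primes in $[u/(1+\delta),u]$ in one class modulo $q$ by $O(1/(\varphi(q)\log y))$. Hence, outside a negligible event,
\begin{equation}\label{eq:Vsmooth}
V\ll x+\frac1{\log y}\int_1^x\xi_u(u)\dd u.
\end{equation}

\step2 We express $\int_0^\infty\xi_z(u)\dd u$ through the Euler products
\[
F_z(\chi,t)=\prod_{p\le z}E_p(\chi(p)p^{-1/2-it}).
\]
Let $n$ run over the integers all of whose prime factors divide $q$. For $(a,q)=1$, expand $\psi(na)=\sum_{\chi\bmod q}\widehat\psi_n(\chi)\chi(a)$. Then $\sum_\chi|\widehat\psi_n(\chi)|^2=1$, and $|\widehat\psi_n(\chi)|\le L^{o(1)}\gamma(\chi)$ by Lemma~\ref{lem:mixed}.

Put $\widetilde\phi(t)=\int_0^1\phi(v)v^{-1/2+it}\dd v$. Then $\int_\RR|\widetilde\phi|^2=2\pi$, and integration by parts gives $\widetilde\phi(t)\ll L^B/|t|$. The $(d+1)$th derivative of the phase $2\pi\sum\theta_iv^i+t\log v$ has modulus $d!\,|t|v^{-d-1}$. Van der Corput's lemma, applied on dyadic intervals, therefore gives $\widetilde\phi(t)\ll(1+|t|)^{-1/(d+1)}$.

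Plancherel's theorem for the Mellin transform and the orthogonality of characters yield
\[
\int_0^\infty\xi_z(u)\dd u=\frac x{2\pi}\sum_{\chi\bmod q}\int_\RR|\widetilde\phi(t)|^2\Big|\sum_{P(n)\le z}\frac{f(n)\widehat\psi_n(\chi)}{n^{1/2+it}}\Big|^2|F_z(\chi,t)|^2\dd t.
\]
Apply Cauchy--Schwarz in $n$, and replace each $\chi$ in $F_z$ by the primitive character $\chi^*$ that induces it. Each operation costs a bounded power of $\prod_{p\mid q}(1-p^{-1/2})^{-1}=L^{o(1)}$. We obtain
\begin{equation}\label{eq:plancherel}
\int_0^\infty\xi_z(u)\dd u\le xL^{o(1)}\cU_z,\qquad\cU_z=\int|F_z|^2\dd\nu.
\end{equation}
Here $\nu$ is the deterministic measure on pairs $(\chi^*,t)$ with density $|\widetilde\phi(t)|^2\sum_nn^{-1/2}|\widehat\psi_n(\chi)|^2$. Its total mass is at most $L^{o(1)}$, and its density is at most
\begin{equation}\label{eq:density}
L^{o(1)}\gamma(\chi^*)^2(1+|t|)^{-2/(d+1)}.
\end{equation}
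The part with $|t|>L^{3B+2}$ has mass at most $L^{-B-2+o(1)}$. By Doob's inequality, $\E\sup_{z\le Y^2}|F_z|^2\ll L$. Outside a negligible event, this part therefore contributes at most $L$ to every $\cU_z$ with $z\le Y^2$.

\step3 We construct one good event for all of $\mathcal T$. A \emph{cell} is a set $J=\{\chi\}\times[n,n+1)$, where $\chi$ is primitive of conductor at most $L^B$ and $n$ is now any integer with $|n|\le2L^{3B+2}$. Put
\[
\gamma_J=\gamma(\chi)(1+|n|)^{-1/(d+1)},\qquad W_J=\frac1L\sup_{z\le Y^2}\int_n^{n+1}|F_z(\chi,t)|^2\dd t.
\]
We claim that, with probability $1-O(L^{-\varepsilon})$,
\begin{equation}\label{eq:cells}
\gamma_J^2W_J\le L^{\beta+\varepsilon}\qquad\text{for every cell }J.
\end{equation}
For the cells with $\chi$ real and $n\in\{-1,0\}$, this follows from $\E W_J\ll1$, the second bound in \eqref{eq:gammasum} and Markov's inequality.

Let $J$ be any other cell, and write $F(t)=F_{Y^2}(\chi,t)$. For $t,t'\in[n,n+1)$, Lemmas~\ref{lem:euler} and~\ref{lem:primes}(a,b) give
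\[
\E|F(t)|^2|F(t')|^{2(\rho-1)}\le L^{1+(\rho-1)^2+o(1)}\min\{L,|t-t'|^{-1}\}^{2(\rho-1)}.
\]
Indeed, the additional terms in (R) involve $\chi^2$ at the frequencies $t+t'$ and $2t'$. Their coefficients $2(\rho-1)$ and $(\rho-1)(\rho-2)$ are nonnegative, so Lemma~\ref{lem:primes}(a) bounds them from above. Apply Minkowski's inequality with exponent $\rho-1\ge1$ under the measure $|F(t)|^2\dd\PP$. It gives
\[
\E|F(t)|^2\Big(\int_n^{n+1}|F(t')|^2\dd t'\Big)^{\rho-1}\le L^{1+(\rho-1)^2+o(1)}\Big(\int_{-1}^1\min\{L,|h|^{-1}\}^2\dd h\Big)^{\rho-1}.
\]
The right side is $L^{\rho+(\rho-1)^2+o(1)}$. Integrate over $t$, and apply Doob's inequality to the submartingale $\int_n^{n+1}|F_z|^2\dd t$. We get $\E W_J^\rho\le L^{(\rho-1)^2+o(1)}$. By \eqref{eq:gammasum} and $2\rho>d+1$, we have $\sum_J\gamma_J^{2\rho}\le L^{o(1)}$. Since $\rho\beta=(\rho-1)^2$, Markov's inequality proves \eqref{eq:cells}.

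\step4 We return to the fixed pair $(x,\alpha)$ and show that many cells cannot contribute together. Put $\Lambda=L^{1+\beta+2\varepsilon}$ and $U_J(z)=\int_J|F_z|^2\dd\nu$. By \eqref{eq:density}, on the event \eqref{eq:cells} we have $U_J(z)\le\Lambda$ for all $J$ and all $z\le Y^2$.

Call the cells $(\chi,n)$ and $(\chi',n')$ \emph{adjacent} if $\chi'=\chi$ and $|n-n'|\le1$, or if $\chi'=\overline\chi$ and $|n+n'+1|\le1$. A cell is adjacent to at most six cells, including itself. Let $k=2B+2$ and
\[
\Pi(z)=\sum U_{J_1}(z)\cdots U_{J_k}(z),
\]
where the sum runs over ordered tuples of pairwise nonadjacent cells. Suppose that all $U_J(z)\le\Lambda$ and that $\sum_JU_J(z)\ge12k\Lambda$. When the cells are chosen one at a time, those adjacent to earlier choices carry at most half of the total. Hence $\Pi(z)\ge\Lambda^k$.

For points $(\chi_i,t_i)$ in pairwise nonadjacent cells, Lemmas~\ref{lem:euler} and~\ref{lem:primes}(a) give
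\[
\E\prod_{i\le k}|F_z(\chi_i,t_i)|^2\le L^{k+o(1)}\qquad(z\le Y^2).
\]
This product, divided by its expectation, is a martingale in $z$ with mean one. Integrating against $\nu^{\otimes k}$, we see that $\Pi(z)$ is bounded by a nonnegative martingale of mean at most $L^{k+o(1)}$. By Doob's maximal inequality and $\beta\ge1/2$,
\[
\PP\Big(\sup_{z\le Y^2}\Pi(z)\ge\Lambda^k\Big)\le L^{-k/2}=L^{-B-1}.
\]
Together with the last assertion of Step~2, this shows that on \eqref{eq:cells}, outside a negligible event,
\begin{equation}\label{eq:Ubound}
\sup_{z\le Y^2}\cU_z\le13k\Lambda.
\end{equation}

\step5 It remains to handle the moving cutoff in \eqref{eq:Vsmooth}. Let $\tau$ be the first prime $z\le Y^2$ with $\cU_z>13k\Lambda$, and let $\tau=Y^2$ if there is none. We have $\cU_1\le L^{o(1)}$, and one Euler factor multiplies $|F_z|^2$ by at most $12$. By \eqref{eq:plancherel}, there is a deterministic $\Theta=x\Lambda L^{o(1)}$ such that $\int_0^\infty\xi_\tau(u)\dd u\le\Theta$ always.

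Put $\zeta(u)=\xi_{\min\{u,\tau\}}(u)$, which is $\FF_u$-measurable. For fixed $u$, the process $\xi_z(u)$ is a submartingale in $z$. Therefore, for every $u_0\in[1,x]$,
\[
\E\Big[\int_{u_0}^x\zeta(u)\dd u\Bigm|\FF_{u_0}\Big]\le\E\Big[\int_{u_0}^x\xi_\tau(u)\dd u\Bigm|\FF_{u_0}\Big]\le\Theta.
\]
Write the $j$th power of $\int_1^x\zeta$ as $j!$ times an integral over $u_1<\dots<u_j$, and condition successively. We obtain $\E(\int_1^x\zeta)^j\le j!\,\Theta^j$. Taking $j$ large and fixed, we find that $\int_1^x\zeta\le L^\varepsilon\Theta$ outside a negligible event.

On the event \eqref{eq:Ubound} we have $\zeta(u)=\xi_u(u)$ for $u\le x$. Hence \eqref{eq:Vsmooth} gives
\[
V\ll x+\frac{L^\varepsilon\Theta}{\log y}\le xL^{\beta+3\varepsilon+o(1)}.
\]
The event \eqref{eq:cells} is common to all pairs, and the negligible events have total probability $O(1/L)$ over $\mathcal T$. This proves \eqref{eq:Vgoal}.\qed

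\end{document}
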